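# The isomorphism and Morita problems for quantized symplectic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the filtered quantizations of conical symplectic singularities up to isomorphism of abstract algebras, for all values of the parameter. We also show that two Morita equivalent quantizations are always equivalent through a Harish-Chandra translation bimodule. This solves the isomorphism and Morita problems for the minimal primitive quotients of $U(\mathfrak g)$, for every semisimple $\mathfrak g$, and the Morita problem for rational Cherednik algebras of type A.

## 1. Introduction

Isomorphisms and Morita equivalences of complex algebras are $\mathbb C$-linear. Let $Y$ be a conical symplectic singularity of dimension $2n>0$. The ring $R=\mathbb C[Y]$ is positively graded, and its Poisson bracket has degree $-d<0$. Let $\pi:X\to Y$ be a $\mathbb Q$-factorial terminalization, and put
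$$U=X^{\rm reg},\qquad \Lambda=\operatorname{Pic}U,\qquad \mathfrak h=\Lambda\otimes\mathbb C=H^2(U,\mathbb C).$$
By [L2], the filtered quantizations of $R$ are algebras $A_\lambda$ indexed by $\lambda\in\mathfrak h/W$, where $W$ is the Namikawa–Weyl group. Quantizing a line bundle $\chi\in\Lambda$ gives a Harish-Chandra $A_{\lambda+\chi}$-$A_\lambda$-bimodule $B_{\lambda,\chi}$, the *translation bimodule*.

The Poisson automorphisms of $Y$, graded or not, act on $\mathfrak h$ through a finite group (§2). Let $W^+$ be generated by this group and $W$. Each codimension 2 leaf has a Kleinian slice, whose exceptional curves are the simple roots of an ADE system. The roots of these systems, called *slice roots*, are curve classes in $U$, so they pair with $\mathfrak h$.

**Theorem.**

1. *If filtered quantizations of conical symplectic singularities $Y$ and $Y'$ are Morita equivalent, then $Y\cong Y'$ as Poisson varieties. In that case $Y$ and $Y'$ have the same quantizations as abstract algebras.*
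2. *$A_\lambda\cong A_\mu$ if and only if $\mu\in W^+\lambda$.*
3. *$A_\lambda$ and $A_\mu$ are Morita equivalent if and only if there is $\chi\in\Lambda$ such that $\lambda+\chi\in W^+\mu$ and the bimodules $B_{\lambda,\chi}$, $B_{\lambda+\chi,-\chi}$ are mutually inverse under multiplication.*
4. *In (3) one can choose $\chi$ so that $\langle\lambda,\alpha\rangle$ and $\langle\lambda+\chi,\alpha\rangle$ have the same sign ($-$, $0$ or $+$) for every slice root $\alpha$ with $\langle\lambda,\alpha\rangle\in\mathbb Z$.*

For a semisimple Lie algebra $\mathfrak g$ with root system $\Phi$, let $\mathcal U_\lambda$ be the central reduction of $U(\mathfrak g)$ with $\rho$-shifted parameter $\lambda$.

**Corollary A.** *The Morita class of $\mathcal U_\lambda$ determines $\mathfrak g$. One has $\mathcal U_\lambda\cong\mathcal U_\mu$ if and only if $\mu\in\operatorname{Aut}(\Phi)\lambda$. The two algebras are Morita equivalent if and only if, for some $w\in\operatorname{Aut}(\Phi)$, the weight $w\mu-\lambda$ is integral and, for all $\alpha\in\Phi$, the numbers $\langle\lambda,\alpha^\vee\rangle$ and $\langle w\mu,\alpha^\vee\rangle$ have the same sign whenever they are integers.*

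Let $H_c$ be the rational Cherednik algebra of $S_N$, with spherical subalgebra $\mathbf eH_c\mathbf e$. Let $\mathcal S$ be the set of rational numbers whose reduced denominator lies in $\{2,\dots,N\}$.

**Corollary B.** *One has $\mathbf eH_c\mathbf e\cong\mathbf eH_{c'}\mathbf e$ if and only if $c'\in\{c,-1-c\}$. The algebras $H_c$ and $H_{c'}$ are Morita equivalent if and only if either $c\notin\mathcal S$ and $c'\in\pm c+\mathbb Z$, or $c,c'\in\mathcal S$ and $|c|-|c'|\in\mathbb Z$.*

### Previous results

- Losev [L2, §3.7] classified quantizations up to *filtered* isomorphism.
- For $\mathfrak{sl}_2$, Corollary A is due to Dixmier [D], Stafford [St] and Hodges [Ho]. Hodges remarked that his K-theoretic method does not settle higher rank.
- For Kleinian singularities, part (2) is due to Bavula–Jordan [BJ] in type A and Levy [Le] in type D. See also [C].
- Berest, Etingof and Ginzburg [BEG2] proved Corollary B for transcendental $c$, and asked for an extension to all $c\notin\mathcal S$.
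- Tikaradze [T] solved the Morita problem for symplectic reflection algebras of products of finite subgroups of $\mathrm{SL}_2$, and for $H_c$ at certain pairs of rational parameters.

I know of no earlier solution for all parameters when $\mathfrak g$ is simple of rank at least two, or when $N\ge3$. The theorem places no restriction on $Y$ or $\lambda$. In particular, $Y$ need not have a symplectic resolution.

### Method

The strategy comes from Losev's classification of Harish-Chandra bimodules [L1]. He restricts a bimodule to the open leaf and decides whether it extends by looking at the Kleinian slices. The Cohen–Macaulay property handles everything of codimension at least four.

An arbitrary Morita bimodule is not Harish-Chandra. However, modulo a suitable prime it becomes a coherent sheaf on $Y$, and the same strategy applies. On the open leaf the bimodule is described by a line bundle. Together with the slices, this determines the parameter and then the extension.

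Passing to centres modulo $p$ follows Belov-Kanel–Kontsevich [BKK]. The use of $\mathbb F_p$-valued parameters and translations follows [T]. The Azumaya algebras are of the kind introduced by Bezrukavnikov–Kaledin [BK]. We construct and split them here for arbitrary $Y$.

## 2. Characteristic zero

We use the following known facts; see [N], [L1, §§2, 4.6], [L2] and [L3, §§2–3].

**(F1)** $X$ is Cohen–Macaulay, $\operatorname{codim}(X\setminus U)\ge4$, $H^0(X,\mathcal O)=R$ and $H^{>0}(X,\mathcal O)=0$. The group $\Lambda$ is finitely generated. The reflexive sheaves $\mathcal O_X(\chi)$ are Cohen–Macaulay [KM, 5.25] and form finitely many classes modulo $\operatorname{Pic}X$. Over the leaves of codimension at most 2, $\pi$ is the minimal resolution $X^s$, and $\operatorname{codim}(X\setminus X^s)\ge2$.

If $V$ is a vector bundle on $U$ and $G$ is a coherent extension of $V^\vee$ to $X$, depth gives
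$$H^i(U,V)=\operatorname{Ext}^i_X(G,\mathcal O_X)\qquad(i\le2).\tag{1}$$
So these modules are finitely generated. The same argument applies after any flat Noetherian base change on $Y$.

**(F2)** We have $\mathfrak h=\mathfrak h_0\oplus\bigoplus_i\mathfrak h_i$ and $W=\prod_i W_i$. Here $\mathfrak h_0$ is the quotient of $\mathfrak h$ by the span of the exceptional divisors. The $\mathfrak h_i$ and $W_i$ are the monodromy invariants in the Cartan space and in the Weyl group $\widetilde W_i$ of the $i$-th slice. Comparing fundamental chambers, $\mu\in W\lambda$ if and only if $\mu_0=\lambda_0$ and $\mu_i\in\widetilde W_i\lambda_i$ for all $i$.

**(F3)** There is a universal graded quantization $\mathcal D$ of $X$ over $\mathbb C[[\mathfrak h,\hbar]]$, with $\deg\hbar=d$. Let $D_\lambda$ be its specialization at $\hbar\lambda$. Then $A_\lambda$ is the algebra of $\mathbb G_m$-finite sections of $D_\lambda$ modulo $\hbar-1$.

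Each $\chi\in\Lambda$ quantizes to an invertible $\mathcal D|_U$-bimodule. This specializes to a $D_{\lambda+\chi}$-$D_\lambda$-bimodule, whose sections give $B_{\lambda,\chi}$ in the same way [BPW, §5.1]. The sheaf $D_0$ has a graded anti-involution $\sigma$, trivial modulo $\hbar$, with $\sigma(\hbar)=-\hbar$ [L4, §2.3].

**(F4)** *Nonzero homogeneous $j$-forms on $Y^{\rm reg}$, $j>0$, have positive degree.* Indeed, use Kebekus's functorial pull-back [Ke] along the action map $\mathbb A^1\times Y\to Y$. A form $\beta$ of degree $w$ restricts to $t^w\beta$ on $\{t\}\times Y^{\rm reg}$ for $t\ne0$, and to zero for $t=0$. Thus $w>0$.

Consequently $c_1:\mathfrak h\to H^1(U,\Omega^1)$ is injective, since a class in its kernel is represented by a global 2-form of degree zero.

### Automorphisms

Let $\mathcal G$ be the group of automorphisms of $Y$ that multiply the bracket by a scalar. It acts on $\Lambda=\operatorname{Pic}X^s$. Let $\mathcal G^0$ be the normal subgroup of elements joined to the identity by an algebraic family in $\mathcal G$ over an irreducible variety. The base can always be taken to be a smooth curve.

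A filtered automorphism in $\mathcal G$ is congruent modulo $\mathcal G^0$ to its associated graded, as one sees by conjugating with the grading action. Call an algebraic torus in $\mathcal G$ *good* if one of its cocharacters defines a positive grading.

**Lemma 2.1.**

(a) *A family in $\mathcal G$ over a smooth connected curve that contains the identity lifts to $X$. The group $\mathcal G^0$ acts trivially on $\Lambda$.*

(b) *Two good tori commute after one of them is conjugated by an element of $\mathcal G^0$.*

(c) *For some positive grading commuting with the given one, $\mathcal G=\mathcal G^0G_{\rm gr}$, where $G_{\rm gr}$ is the linear algebraic group of graded Poisson automorphisms.*

(d) *Positive gradings from the same good torus, for which the bracket has negative degree, give the same algebras $A_\lambda$.*

Compare [XZ, §6] for a formal analogue of (b).

*Proof.* (a) Let $\Delta$ be the curve. The family lifts to $X^s\times\Delta$, because $X^s$ is obtained by repeatedly blowing up reduced singular loci. Since $\operatorname{Pic}X^s$ is finitely generated, $\operatorname{Pic}(X^s\times\Delta)=\Lambda\oplus\operatorname{Pic}\Delta$. Hence the family acts trivially on $\Lambda$. It therefore acts on $X=\operatorname{Proj}\bigoplus_jH^0(X^s,L^j)$, where $L$ is ample on $X$.

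(b) Orbits of $\mathcal G^0$ are irreducible and open in their closures: choose a family through the identity that sweeps out a subset of the orbit of maximal dimension. Each of the two vertices lies in the orbit closure of the other, so they lie in one orbit. We may thus assume that the tori $T_1,T_2$ have the same vertex, with ideal $\mathfrak m$.

Choose $c$ so that, for both gradings, minimal homogeneous generators have degree at most $c$, and their relations and brackets are given by polynomials of ordinary degree at most $c$. Take $M>c^2+1$. The tori generate a connected algebraic subgroup of $\operatorname{Aut}(R/\mathfrak m^M)$. After conjugating, their images therefore commute.

Choose common eigenvectors in $\mathfrak m/\mathfrak m^M$ that give a basis of $\mathfrak m/\mathfrak m^2$. Lift them to $T_1$-eigenvectors $x_j$ and to $T_2$-eigenvectors $x_j'$. A polynomial of degree at most $c$ in either set of generators vanishes as soon as its value lies in $\mathfrak m^{M-1}$. So both sets satisfy the same relations and bracket formulas.

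Thus $b:x_j\mapsto x_j'$ is a Poisson automorphism, and $b^{-1}T_2b$ commutes with $T_1$. Since $b\equiv1\pmod{\mathfrak m^M}$, conjugation by the first grading contracts $b$ to the identity. Hence $b\in\mathcal G^0$.

(c) Let $T$ be a maximal good torus containing the grading. By (b), $\mathcal G=\mathcal G^0N(T)$. The normalizer permutes the weights of $\mathfrak m/\mathfrak m^2$, so it acts on cocharacters through a finite group. The sum of the conjugates of the given grading is a positive grading centralized by $N(T)$. The bracket has negative degree for it, so rescaling makes each element of $N(T)$ Poisson.

(d) The subtorus that preserves the bracket acts on $A_\lambda$ by filtered automorphisms [L2, §3.7]. After multiplying the gradings by positive integers, they differ by a cocharacter of this subtorus. Shift the filtration on each weight space accordingly. This does not change the underlying formal quantization, and that quantization determines the parameter [L1, §2.3]. ∎

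## 3. Reduction modulo $p$

Let $S\subset\mathbb C$ be a finitely generated ring, smooth over $\mathbb Z$, over which the finitely many data under consideration are defined. We invert elements of $S$ freely.

A *point* is a homomorphism $S\to\mathbb F_p$. Points are Zariski dense by Chebotarev's theorem, and each lifts to $\mathbb Z/p^2$. We use the same letters for reductions and put $k=\overline{\mathbb F}_p$. The symbol $\Lambda$ always denotes the group from characteristic zero. We write $F$ for the Frobenius over $\mathbb F_p$, extended $k$-linearly.

By generic flatness and (1), we may assume the following at every point.

- $p>2n$, and $p$ is prime to $2d\,|\Lambda_{\rm tors}|$.
- The normality, depth, codimension and vanishing statements of (F1) hold. The exceptional divisors are geometrically irreducible.
- Over a separable closure of the generic point of each codimension 2 leaf, the fibre of $\pi$ is the same ADE configuration of lines, with the same pairing with $\Lambda$.
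- 1-forms and 2-forms on $Y^{\rm reg}$ have positive degree, and $\Lambda/p\to H^1(U,\Omega^1)$ is injective.

Since $Y$ has rational Gorenstein singularities, we may also assume by [Ha] that the Cartier trace $\operatorname{Tr}:F_*R\to R$, defined by the symplectic volume form, is surjective. In particular $Y$ is Frobenius split.

Fix an ultrafilter on the points that contains every nonempty Zariski open set. "Almost all" refers to it. The ultraproduct of the fields $k$ contains $S$, is algebraically closed, and has the cardinality of the continuum. We identify it with $\mathbb C$ over $S$. By Łoś's theorem, algebraic data of bounded degree at almost all points correspond to such data over $\mathbb C$. We call this *transfer*.

**Lemma 3.1.** *For suitable $S$, the sheaf $\mathcal D$, the anti-involution $\sigma$, and the bimodules attached to a finite generating set of $\Lambda$ have flat models over $S$, to all orders.*

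*Proof.* Choose generators $\chi_j$ such that $\mathcal O_X(\chi_j)$ is globally generated, $H^1(U,\chi_j)=0$, and $\chi_1$ is very ample. Let $\mathfrak n$ be the augmentation ideal of $\mathbb C[\mathfrak h,\hbar]$. Let $\mathcal A$ and $M$ be the $\mathbb G_m$-finite sections of $\mathcal D$ and of the bimodule $\mathcal L$ quantizing $\chi_j$. Then $\mathcal A/\mathfrak n\mathcal A=R$ and $M/\mathfrak nM=H^0(U,\chi_j)$.

Fix a homogeneous $m\in M\setminus\mathfrak nM$. Every homogeneous $m'\in M$ satisfies a relation $m'a=mb$ with $a\notin\mathfrak n\mathcal A$. To see this, let $N'=\mathcal A/J$ be the submodule of $N=M/m\mathcal A$ generated by $m'$. By the Artin–Rees lemma for centrally generated ideals, $N'/\mathfrak nN'$ is a subquotient of some $N/\mathfrak n^qN$. It is therefore a torsion $R$-module, so $J\not\subset\mathfrak n\mathcal A$.

On a small principal open set $Y_f\subset Y^{\rm reg}$ we have $\mathcal L=m\mathcal D$. There, finitely many fractions $ba^{-1}$ express the generators of $M$ and the left action of the generators of $\mathcal A$ on $m$. Choose a model $\mathcal A_S$, free over $S[\mathfrak h,\hbar]$, for which these fractions and $\sigma$ are defined over $S$. Ore localization modulo powers of $\mathfrak n$ introduces no scalar denominators. So we obtain models on $Y_{f,S}$.

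For open $V\subset X_S$, define $\mathcal D_S(V)$ and $\mathcal L_S(V)$ as the sections over $V\cap Y_{f,S}$ whose complexifications extend to $V_{\mathbb C}$. By normality, the same rule applied to functions gives $\mathcal O_{X_S}$.

The resulting map $\mathcal D_S\to\mathcal O_{X_S}$ is onto. Indeed, the affine charts defined by $\chi_1$ are generated by $R$ and by symbols of ratios of generators of $M$. Lift an $S$-basis of the ring of such a chart. Induction on the $\mathfrak n$-adic order shows that the lifts form a topological basis over $S[[\mathfrak h,\hbar]]$. Finally, $\mathcal L_S$ is a bimodule by construction, and on $U_S$ it is locally freely generated by one of the generators of $M$. ∎

Tensor products and inverses give models of the bimodules for all $\chi\in\Lambda$.

**Lemma 3.2.** *Let $\mathcal L$ be such a bimodule, specialized at a parameter defined over $S$. After localizing $S$, every homogeneous section of $\mathcal L$ over $U$ at a point lifts to $S$.*

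*Proof.* Compare [L1, §2.5]. Put $L=\mathcal L/\hbar$. Let $N_m\subset H^0(U_S,L)$ and $K_m\subset H^1(U_S,L)$ be the images of $H^0(U_S,\mathcal L/\hbar^m)$ under reduction and under the connecting map. Then $N_m/N_{m+1}\cong K_m/K_{m-1}$.

By (1), the increasing chain $K_m$ stabilizes, say at $m_0$. For $m\ge m_0$, a lift modulo $\hbar^m$ can then be corrected by a multiple of $\hbar^{m-m_0}$ so that it lifts one step further. Hence all elements of $N_{m_0}$ lift to $\mathcal L$.

By generic freeness, the finitely many exact sequences defining $N_{m_0}$ commute with reduction. So at a point every homogeneous section agrees modulo $\hbar$ with one defined over $S$. Induction on the degree finishes the proof. ∎

## 4. The centre

Work over $\mathbb F_p$ at a point. For $\nu\in\Lambda$, choose a word in the $\chi_j^{\pm1}$ representing $\nu$. It gives an invertible $D_\nu$-$D_0$-bimodule $\mathcal L_\nu$ on $U$.

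A lift of the parameter to $\mathbb Z/p^2$ defines the usual bracket $\{z,z'\}_p=p^{-1}[\tilde z,\tilde z']$ on the centre of $D_\nu$.

**Proposition 4.1.** *There are homomorphisms $s:\mathcal O_U\to D_\nu$ that lift $f\mapsto f^p$ and multiply degrees by $p$, such that the centre of $D_\nu$ is $s(\mathcal O_U)[[\hbar]]$. They are intertwined by $\mathcal L_\nu$, and for $\nu=0$ the map $s$ is $\sigma$-invariant. Moreover*
$$\{s(f),s(g)\}_p=-\hbar^p s(\{f,g\}).$$

*Proof.* We work on affine open sets. Write $H_f=\{f,\cdot\}$, and let $\mathsf C$ be the Cartier operator. An $\hbar$-linear derivation $\delta$ of $D_\nu$ determines a closed 1-form $\alpha_\delta$ by $\alpha_\delta(H_g)=\delta(g)\bmod\hbar$. The reduction of $\delta$ is Hamiltonian exactly when $\mathsf C\alpha_\delta=0$.

Suppose that $z=\tilde g^p-\hbar^{p-1}g'$ is central modulo $\hbar^{p+1}$, where $\tilde g$ lifts $g$. Then $H_{g'}=H_g^p$. We use the identity $\delta(\tilde g^p)=(\operatorname{ad}\tilde g)^{p-1}\delta(\tilde g)$ and Cartier's formula $\langle\mathsf C\alpha,\xi\rangle^p=\alpha(\xi^p)-\xi^{p-1}(\alpha(\xi))$. They give
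$$\delta(z)\equiv-\hbar^{p-1}\langle\mathsf C\alpha_\delta,H_g\rangle^p\pmod{\hbar^p}.\tag{2}$$

*Step 1: $p$-th powers have central lifts.* Let $Z_j$ be the subalgebra of elements that are central modulo $\hbar^j$. For $z\in Z_j$, put $\delta_z=\hbar^{-j}\operatorname{ad}z$ and $o_j(z)=\mathsf C\alpha_{\delta_z}$. If $o_j(z)=0$, then adding a multiple of $\hbar^{j-1}$ moves $z$ into $Z_{j+1}$. We prove $o_j=0$ by induction. The case $j=1$ is clear.

Let $j\ge2$. By induction, $Z_j$ maps onto $\mathcal O_U^p$, and $o_j(\hbar z')=o_{j-1}(z')=0$. So $o_j(z)$ depends only on the function $f$ with $z\equiv f^p$. It is a derivation in $f$. Hence $\beta(H_f,H_g)=\langle o_j(z),H_g\rangle$ defines a global section of $\Omega^1\otimes\Omega^1$, of degree $d-(j-1)d/p$.

This section is zero unless $p\mid j-1$. In that case $j\ge p+1$ and $\deg\beta\le0$. Starting the corrections from $\tilde f^p\in Z_p$, we can take $z=\tilde f^p-\hbar^{p-1}f'$. Since $\delta_z(z)=0$, formula (2) gives $\beta(H_f,H_f)=0$. Thus $\beta$ is a 2-form of nonpositive degree, so it vanishes.

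It follows that the centre is a flat deformation of $\mathcal O_U^p$. Moreover, each $f^p$ has a central lift of the form $\tilde f^p-\hbar^{p-1}f'$.

*Step 2: this deformation is trivial.* First, $H^1(U,\Omega^1)$ has no negative degrees. We use Raynaud's argument from [DI]. If there were a negative degree, there would be a smallest one, $w$, by (1). The conjugate spectral sequence degenerates by [DI], so $H^2_{dR}(U)$ would be nonzero in degree $pw$. But $H^0(\Omega^2)$, $H^1(\Omega^1)$ and $H^2(\mathcal O)$ all vanish in that degree.

Now construct $s$ for $D_0$ order by order, equivariantly for the linearly reductive group $\mathbb G_m\times\langle\sigma\rangle$. Local lifts exist by smoothness. The obstruction at order $j$ is an invariant element of $\hbar^jH^1(U,T_U)$. Via the symplectic form, it has degree $d-jd/p$ in $H^1(U,\Omega^1)$. It therefore vanishes unless $j=p$. For $j=p$ it vanishes because $\sigma(\hbar^p)=-\hbar^p$. Transport $s$ to $D_\nu$ through $\mathcal L_\nu$.

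*Step 3: the bracket.* For homogeneous $f$, two homogeneous central lifts of $f^p$ differ by a multiple of $\hbar^p$. So $s(f)$ has the form required in (2). Lifting that expression to $\mathbb Z/p^2$ gives
$$p^{-1}\operatorname{ad}\widetilde{s(f)}\equiv\hbar f^{p-1}H_f\pmod{\hbar^2}.$$
Divide by $\hbar$ and apply (2) with $\alpha=-f^{p-1}df$. This proves the formula modulo $\hbar^{p+1}$.

The coefficient of $\hbar^j$ in the bracket is a bivector field of degree $-jd/p$, so it is zero unless $p\mid j$. For $j\ge2p$ it corresponds to a 2-form of nonpositive degree, so it is zero as well. ∎

## 5. Splitting bundles

Push $D_\nu$ and the bimodules forward from $U$ to $X$. By depth, the results are flat deformations of the sheaves $F_*\mathcal O_X(\chi)$, regarded as modules through $s$. The $\mathbb G_m$-action contracts $Y\times\mathbb A^1_\hbar$, and $\pi$ is projective. So equivariant Grothendieck existence algebraizes these sheaves over $X\times\mathbb A^1_\hbar$, as in [BK].

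Every nonempty closed $\mathbb G_m$-stable subset of $X\times\mathbb A^1$ meets $\hbar=0$. Hence the algebraized sheaves are maximal Cohen–Macaulay, and they are locally free on $U\times\mathbb A^1$. Taking closures in $X\times\mathbb A^1$ and using Krull's theorem also gives:

$(*)$ *An irreducible closed stable subset of $U\times\mathbb A^1$ of codimension at most one meets $U\times\{0\}$.*

Write $\mathfrak D_\nu$ and $\mathfrak L_\nu$ for the fibres at $\hbar=1$. By (F1), graded Nakayama and depth,
$$H^0(U,\mathfrak D_\nu)=A_\nu,\qquad H^1(U,\mathfrak D_\nu)=0.\tag{3}$$
From now on we extend scalars to $k$.

**Lemma 5.1.** *On $U$, the algebra $\mathfrak D_\nu$ is Azumaya of degree $p^n$, and it splits étale locally on $Y$. The bimodules are invertible at $\hbar=1$, compatibly with tensor products.*

A related splitting theorem, proved differently, is in [KT].

*Proof.* The non-Azumaya locus in $U\times\mathbb A^1$ is the zero set of a determinant. Suppose that it has a component other than $U\times\{0\}$. By $(*)$, this component contains an arc $\operatorname{Spec}k[[t]]$ on which $\hbar$ is a nonzero nonunit.

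The algebra on the arc deforms $k[x_1,\dots,x_{2n}]/(x_i^p)$, and $\hbar^{-1}[\ ,\ ]$ reduces to a nondegenerate bracket. This Poisson algebra is simple and has centre $k$. Saturating ideals and central elements and reducing modulo $t$ shows that the generic fibre is central simple. This is a contradiction.

The bimodules are invertible for $\hbar\ne0$ because of their ranks. Multiplication maps between them are isomorphisms near $\hbar=0$, and elsewhere they can fail only along divisors. By $(*)$ they are isomorphisms everywhere on $U\times\mathbb A^1$.

For the splitting, rescale the reduced trace by a power of $\hbar$ so that the resulting map $\tau$ is regular and nonzero along $\hbar=0$. Its reduction $F_*\mathcal O_U\to\mathcal O_U$ kills Poisson brackets. Under the volume form, brackets locally span the exact top forms. By the Cartier isomorphism, the reduction is therefore $u\operatorname{Tr}$ for some nonzero $u\in R$.

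The form $\tau(ab)$ is nondegenerate for $\hbar\ne0$ and at the generic point of $\hbar=0$. So its discriminant has no zeros on $U\times\mathbb A^1$. Thus $u$ is a unit, hence a constant. Lift a homogeneous element of Cartier trace $1$. Its $\tau$-trace has degree zero, so it is a nonzero constant. We conclude that some $a\in A_\nu$ has reduced trace $1$.

At any $y\in Y(k)$, the reduced characteristic polynomial of $a$ must then have a root of multiplicity prime to $p$. Over the henselization at $y$, Hensel's lemma gives an idempotent whose reduced rank is prime to $p$. The generic index divides both this rank and $p^n$, so it is $1$. The Brauer group of a regular integral scheme embeds in that of its function field. This proves the splitting. ∎

Since $R$ is normal, it follows that $Z(A_\nu)=s(R)$.

For $y\in Y(k)$, put $U_y=U\times_Y\operatorname{Spec}\widehat R_y$. Choose a splitting $\mathfrak D_0|_{U_y}=\mathcal End(E_0^y)$, and set $E_\nu^y=\mathfrak L_\nu\otimes_{\mathfrak D_0}E_0^y$. These bundles have rank $p^n$ and are defined up to a common twist by a line bundle. By (3) they are *rigid*, meaning that $H^1(\mathcal End\,E)=0$.

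**Lemma 5.2.** *Let $(\mathfrak o,\mathfrak m)$ be a complete Noetherian local ring with coefficient field $\kappa$. Let $V$ be a separated $\mathfrak o$-scheme of finite type with $H^0(V,\mathcal O)=\mathfrak o$. For a smooth connected affine curve $\Delta$ over $\kappa$, let $\mathfrak o_\Delta$ be the $\mathfrak m$-adic completion of $\mathfrak o\otimes\kappa[\Delta]$. Assume that vector bundles on $V\otimes\mathfrak o_\Delta$ have finitely generated $H^1$. If such a bundle $\mathcal E$ has a rigid fibre $\mathcal E_{t_0}$, then $\mathcal E_t\cong\mathcal E_{t_0}$ for all but finitely many $t\in\Delta(\kappa)$.*

*Proof.* Let $\mathcal E^0$ be the constant family with fibre $\mathcal E_{t_0}$. The quotient of $H^1(\mathcal Hom(\mathcal E^0,\mathcal E))$ by a local parameter at $t_0$ embeds in $H^1(\mathcal End\,\mathcal E_{t_0})=0$. By Nakayama's lemma this module vanishes at $(\mathfrak m,t_0)$.

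So the identity at $t_0$ extends, up to a unit, to a map $u:\mathcal E^0\to\mathcal E$. In the same way it extends to $v:\mathcal E\to\mathcal E^0$. The element $\det(vu)\in\mathfrak o_\Delta$ has nonzero image in $\kappa[\Delta]$. Away from the zeros of that image, $u_t$ is an isomorphism. ∎

**Lemma 5.3.** *Let $\Phi_t$ be a family of compatible automorphisms of $X$ and $Y$ over a smooth connected curve. Fix $y$ and finitely many $\nu$. Up to isomorphism and a common twist, the bundles $\Phi_t^*E_\nu^{\Phi_t(y)}$ on $U_y$ do not depend on $t$.*

*Proof.* Fix $t_0$, and choose an étale neighbourhood of $\Phi_{t_0}(y)$ over which $\mathfrak D_0$ splits. On an étale neighbourhood $\Delta$ of $t_0$, the map $t\mapsto\Phi_t(y)$ lifts to it. By Hensel's lemma, so does the corresponding map from the spectrum of $(\widehat R_y)_\Delta$.

The bundles therefore form families, to which Lemma 5.2 applies by (1). So the class at $t_0$ occurs for all but finitely many $t$. This holds for every $t_0$, so the class is constant. ∎

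Let $\widehat R$ be the completion at the vertex. Write $\widehat U$ and $E_\nu$ for the corresponding objects, and let $\widehat Y^\circ\subset\widehat U$ be the preimage of $Y^{\rm reg}$. The exceptional divisors remain prime in $\widehat U$, because completions of positively graded domains are domains. They freely generate the kernel of the surjection $\operatorname{Pic}\widehat U\to\operatorname{Pic}\widehat Y^\circ$.

**Lemma 5.4.** *The groups $\operatorname{Pic}\widehat Y^\circ$ and $\operatorname{Pic}\widehat U$ have no $p$-torsion, and $\Lambda/p\to\operatorname{Pic}(\widehat U)/p$ is injective. After a common twist,*
$$c_1(E_\nu)=p^{n-1}\nu\quad\text{in }\operatorname{Pic}\widehat U.\tag{4}$$

*Proof.* A trivialization of $L^p$ on $\widehat Y^\circ$ gives local units $u_i$. The forms $d\log u_i$ glue to a form $\alpha$ with $\mathsf C\alpha=\alpha$. Expand $\alpha$ in its homogeneous components, which have positive degrees.

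The lowest component is killed by $\mathsf C$, so it is locally exact. Since $\mathcal O\to F_*\mathcal O$ splits, it equals $df$ for a homogeneous $f\in R$. Dividing the trivialization by $1+f$ removes this component. Iterating converges in $\widehat R^\times$ and gives $\alpha=0$. The $u_i$ are then $p$-th powers, so $L$ is trivial. This proves both statements about torsion.

Injectivity follows by taking Chern classes in $H^1(\widehat U,\Omega^1)=H^1(U,\Omega^1)\otimes\widehat R$, which contains $H^1(U,\Omega^1)$.

For a coherent sheaf $G$ of rank one on $U$, defined over $\mathbb F_p$, we have
$$c_1(F_*G)-c_1(F_*\mathcal O)=p^{2n-1}c_1(G),\tag{5}$$
because $F$ has degree $p^{2n-1}$ on each prime divisor. Also, $c_1$ is constant in flat families over $\mathbb A^1$. Hence $c_1(\mathfrak L_\nu)-c_1(\mathfrak D_0)=p^{2n-1}\nu$. On $\widehat U$ the left side equals $p^n(c_1E_\nu-c_1E_0)$. So it remains to arrange $c_1E_0=0$.

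The anti-involution identifies $\mathfrak D_0^{op}$ with the fibre at $\hbar=-1$. This fibre is the pull-back of $\mathfrak D_0$ by an element of $\mathbb G_m$. By Lemma 5.3, $E_0^\vee\cong E_0\otimes L$ for a line bundle $L$. Thus $2c_1E_0$ is divisible by $p^n$. As $p$ is odd, so is $c_1E_0$, and a twist makes it zero. ∎

## 6. The Kleinian slices

Localize $\widehat R$ at the generic point of a codimension 2 leaf, strictly henselize, and complete. The resulting ring $\mathfrak o$ is a rational double point with infinite residue field $\kappa$. The surface $\Sigma=U\times_Y\operatorname{Spec}\mathfrak o$ is its minimal resolution and has trivial canonical bundle. Let $\Sigma^\circ$ be the complement of the closed fibre. By flat base change, rigid bundles on $\widehat U$ stay rigid on $\Sigma$.

The degrees of a bundle $E$ on the exceptional curves define a weight $\deg E$. Let $Q$ be the root lattice and $\widetilde W$ the Weyl group.

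**Lemma 6.1.** *Let $E$ and $E'$ be rigid bundles of rank $r\ge2$ on $\Sigma$.*

(a) *If $E|_{\Sigma^\circ}\cong E'|_{\Sigma^\circ}$, then $\deg E'\in\widetilde W\deg E+rQ$. If moreover $\deg E'=\deg E$, the given isomorphism extends to $\Sigma$.*

(b) *If $E$ and $E'$ have the same indecomposable summands, then their degrees lie in the same facet of the hyperplane arrangement $\langle\cdot,\alpha\rangle\in r\mathbb Z$.*

*Proof. Step 1: reflections.* We use a form of the Seidel–Thomas spherical twist. Let $C$ be an exceptional curve. Then $E|_C$ is rigid, so $E|_C=\mathcal O(a)^u\oplus\mathcal O(a+1)^{r-u}$. Put
$$N=\mathcal O_C(a)^u,\qquad E^-=\ker(E\to N),\qquad s_CE=E^-((a+1)C).$$
When $E|_C$ has a single slope, both choices of $a$ give the same $s_CE$. So $s_C$ commutes with direct sum decompositions. It preserves $E|_{\Sigma^\circ}$ and acts on degrees by the simple reflection. Since $E^-|_C=\mathcal O(a+1)^{r-u}\oplus\mathcal O(a+2)^u$, we also have $s_C^2E=E$.

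We check that $s_CE$ is rigid. We have $\operatorname{Ext}^1(N,N)=0$ and $\operatorname{Hom}(N,N)\cong\operatorname{Hom}(E,N)$, so $\operatorname{Hom}(E^-,N)=0$. Thus $\operatorname{Ext}^1(E^-,E^-)$ is the kernel of $\operatorname{Ext}^1(E^-,E)\to\operatorname{Ext}^1(E^-,N)$. The source embeds in $\operatorname{Ext}^2(N,E)$, because $E$ is rigid. The map $\operatorname{Ext}^2(N,E)\to\operatorname{Ext}^2(N,N)$ is Serre dual to the isomorphism above. So the kernel is zero.

The moves $s_C$ and the twists by $\mathcal O(\pm C)$ realize the action of $\widetilde W\ltimes rQ$. They bring $\deg E$ into the alcove
$$\deg_CE\ge0\ \text{ for all }C,\qquad \deg_ZE\le r,$$
where $Z$ is the fundamental cycle, that is, the highest root.

*Step 2: in this alcove, $E$ is globally generated and $H^1(E^\vee)=0$.* Compare [AV]. The divisor $Z$ is the scheme-theoretic closed fibre, and $-Z$ is nef [Li]. For each $C$, a chain of positive roots from $C$ to $Z$ filters $\ker(\mathcal O_Z\to\mathcal O_C)$ by sheaves $\mathcal O_{C'}(-1)$.

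All summands of all $E|_{C'}$ have nonnegative degree. This filtration and the theorem on formal functions show that $H^0(E)\to H^0(E|_C)$ is onto. Hence $E$ is globally generated.

General sections now give an extension $0\to\mathcal O^{r-1}\to E\to L\to0$ with $L=\det E$. Let $\xi\in H^1(L^{-1})^{r-1}$ be its class. Then $H^1(E^\vee)=0$ exactly when the components of $\xi$ generate $H^1(L^{-1})$.

The minimal number of generators of that module is
$$h^1(L^{-1}|_Z)=\max(0,\deg_ZL-1)\le r-1.$$
To compute this, use the filtration starting from a curve on which $L$ is positive, if there is one. Choose a generating tuple $\xi'$ and apply Lemma 5.2 to the extensions $(1-t)\xi+t\xi'$. For general $t$ the tuple generates and the bundle is isomorphic to $E$. So $H^1(E^\vee)=0$.

*Step 3: conclusion.* By local duality, $H^1_Z(E)=0$, so $H^0(\Sigma,E)=H^0(\Sigma^\circ,E)$. Thus a rigid bundle with degree in the alcove is the sheaf generated by its sections over $\Sigma^\circ$. It is therefore determined by its restriction to $\Sigma^\circ$.

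Moving $E$ and $E'$ into the alcove proves the first claim of (a). If the degrees agree, apply the same moves to both bundles and then undo them. This proves the second claim.

For (b), apply to both bundles the moves that bring $E$ into the alcove. On every summand $V$ of $E$, the additive functions $\deg_CV$ and $\operatorname{rk}V-\deg_ZV=h^0(V^\vee|_Z)$ are nonnegative. So each is nonnegative on $E'$, and vanishes on $E'$ exactly when it vanishes on $E$. ∎

## 7. Proof of the theorem

Let $A'$ be a quantization of $Y'$ that is Morita equivalent to $A_\lambda$. Write $A'=e\operatorname{Mat}_l(A_\lambda)e$ for a full idempotent $e$, and define these data over $S$. At each point, choose $\bar\lambda\in\Lambda$ representing the reduction of $\lambda$. Do the same for the parameter of $A'$.

**Step 1: the singularity.** At each point, $z\mapsto ze$ identifies the centres. It preserves $\{\ ,\ \}_p$, because the equivalence lifts to $\mathbb Z/p^2$. By Proposition 4.1, we obtain a Poisson isomorphism between the reductions of $Y$ and $Y'$.

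There is a constant $M$, independent of the point, such that $A'_{\le m}\subset\operatorname{Mat}_l((A_\lambda)_{\le Mm})$ for $m\ge1$. The same holds with the algebras interchanged. Since $s$ multiplies degrees by $p$ on both sides, these Poisson isomorphisms and their inverses have bounded degree. Transfer gives a Poisson isomorphism $\varphi:Y\to Y'$ over $\mathbb C$. With Lemma 2.1(b) and (d), this proves part (1).

**Step 2: normalization.** We may now start again with $Y'=Y$, $A'=A_\mu$, and the grading of Lemma 2.1(c). Elements of $W$ and of $G_{\rm gr}$ give filtered isomorphisms between the corresponding quantizations. This proves the "if" parts of (2) and (3).

Include in $S$ the finitely many such isomorphisms that come from $W$ and from representatives of the components of $G_{\rm gr}$. A filtered isomorphism induces a filtered map of centres with the corresponding associated graded. So after replacing $\mu$ by a $W^+$-conjugate, we may assume $\varphi\in\mathcal G^0$.

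This condition is unaffected by replacing $\mu$ with a $W$-conjugate or by changing the chosen words. Those operations change $\varphi$ by filtered automorphisms with trivial associated graded.

By Lemma 2.1(a) and transfer, at almost all points $\varphi$ is joined to the identity by a family as in Lemma 5.3.

**Step 3: the class $\chi$.** Adjoin $t$ with $t^d=\hbar$. Homogenize $e$ to a matrix $\tilde e$ over the Rees algebra, so that $\tilde e^2=t^m\tilde e$ for some $m$. Let $\mathcal P$ be the image of $\tilde e$ on $D_\lambda[t]^l|_U$. Put
$$G=\mathcal P/t\mathcal P,\qquad \chi=c_1(G)\in\Lambda.$$
If the equivalence is an isomorphism, we take $l=1$ and $e=1$, so that $\chi=0$.

If $\tilde ex=t^{m+1}x'$, then $\tilde e(x-tx')=0$. So $G$ is the quotient of $\mathcal O_U^l$ by the image of $\ker(\tilde e\bmod t^{m+1})$. After localizing $S$, its formation therefore commutes with reduction.

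At a point, put $E=E_{\bar\lambda}$ and $E'=eE^l$ on $\widehat U$. Since $e$ is full, $\operatorname{add}E'=\operatorname{add}E$, where $\operatorname{add}$ denotes the direct summands of finite direct sums. In particular $E'$ is rigid.

By Step 2 and Lemma 5.3, $\mathcal End\,E'\cong\mathcal End\,E_{\bar\mu}$ on $\widehat Y^\circ$. Hence there is a line bundle $L$ on $\widehat U$ such that
$$E'|_{\widehat Y^\circ}\cong(E_{\bar\mu}\otimes L)|_{\widehat Y^\circ}.\tag{6}$$
In particular $E'$ has rank $p^n$, and $G$ has rank one.

The sheaf $e\mathfrak D_{\bar\lambda}^l$ degenerates flatly to $F_*G$, and it restricts to $\mathcal Hom(E,E')$ on $\widehat U$. By (4), (5) and the absence of $p$-torsion,
$$c_1(E')=p^{n-1}(\bar\lambda+\chi).\tag{7}$$

**Step 4: the parameter.** First take determinants in (6) on the open leaf. By (4) and (7), we get $\bar\lambda+\chi-\bar\mu=pL$ in $\operatorname{Pic}\widehat Y^\circ$. By Lemma 5.4, the class of $\bar\lambda+\chi-\bar\mu$ in $\Lambda/p$ is a combination of exceptional divisors.

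Next apply Lemma 6.1(a) to (6) on the $i$-th slice, with $r=p^n$. After dividing by $p^{n-1}$, it gives $(\bar\lambda+\chi)_i\in\widetilde W_i\bar\mu_i$ modulo $p$.

The class $\chi$ does not depend on the point, and the groups $\widetilde W_i$ are finite. So transfer and (F2) give
$$\lambda+\chi\in W\mu.$$
For an isomorphism $\chi=0$, which proves (2).

By Lemma 6.1(b), $\bar\lambda_i$ and $(\bar\lambda+\chi)_i$ lie in the same facet of the arrangement $\langle\cdot,\alpha\rangle\in p\mathbb Z$. Suppose that $\langle\lambda,\alpha\rangle=a\in\mathbb Z$. Then $\langle\bar\lambda,\alpha\rangle\equiv a\pmod p$. For large $p$, the facet condition forces $a$ and $a+\langle\chi,\alpha\rangle$ to have the same sign. This proves (4) for our $\chi$.

**Step 5: extension.** We may now take $\mu=\lambda+\chi$ and $\bar\mu=\bar\lambda+\chi$. For $\bar\mu$ we use the word for $\bar\lambda$ followed by a fixed word for $\chi$.

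Now $c_1E'=c_1E_{\bar\mu}$. So $L|_{\widehat Y^\circ}$ is $p^n$-torsion, hence trivial. By Lemma 6.1(a) and faithful flatness, the isomorphism $E'\cong E_{\bar\mu}$ on $\widehat Y^\circ$ extends across the generic point of every exceptional divisor. By normality it extends to $\widehat U$. Consequently
$$\operatorname{add}E^y_{\bar\lambda}=\operatorname{add}E^y_{\bar\mu}\tag{8}$$
when $y$ is the vertex.

Let $B$ and $B'$ be the spaces of sections on $U$, at $\hbar=1$, of the bimodule attached to $\chi$ and of its inverse. Condition (8) says that the multiplication maps $B\otimes B'\to A_\mu$ and $B'\otimes B\to A_\lambda$ are onto at $y$. So the set where (8) fails is closed. By Lemma 5.3 it is $\mathbb G_m$-stable. It misses the vertex, so it is empty.

By equivariance, every section at $\hbar=1$ is a sum of specializations of homogeneous sections. By Lemma 3.2 these lift to $S$. Thus the cokernels of the two multiplication maps over $S$ vanish at almost all points. They are quotients of filtered algebras whose associated graded algebras are commutative and finitely generated. So generic freeness shows that they vanish over $\mathbb C$.

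Hence $B_{\lambda,\chi}$ and $B_{\lambda+\chi,-\chi}$ are mutually inverse. This proves (3) and completes the proof. ∎

## 8. Proofs of the corollaries

*Corollary A.* Here $Y$ is the nilpotent cone, $X=T^*(G/B)$, $\Lambda$ is the weight lattice and $A_\lambda=\mathcal U_\lambda$. The vertex is the only zero-dimensional leaf, and $\mathfrak m/\mathfrak m^2=\mathfrak g$ as a Lie algebra. So the Poisson variety $Y$ determines $\mathfrak g$.

Scaling joins any Poisson automorphism to its linear part, which lies in $\operatorname{Aut}\mathfrak g$. Hence $W^+=\operatorname{Aut}(\Phi)$. The exceptional curves over the subregular orbits have the classes of the simple coroots. By folding, the slice roots give exactly the coroots.

Parts (1)–(4) now give everything except the sufficiency of the Morita criterion. For that, conjugate $\lambda$ and $w\mu$ by one Weyl group element so that $\lambda$ is dominant. Then both weights are dominant, have the same stabilizer, and differ by an integral weight. The translation principle [BG] gives the equivalence. ∎

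*Corollary B.* Here $X$ is the Hilbert scheme of $N$ points in the plane with centre of mass zero. We have $\Lambda=\mathbb Z$, $W=W^+=\{\pm1\}$ and $\mathbf eH_c\mathbf e=A_{c+1/2}$. Part (2) gives the first claim.

Since $H_c\cong H_{-c}$, we may assume that neither $c$ nor $c'$ is a negative element of $\mathcal S$. Then both algebras are Morita equivalent to their spherical subalgebras [GS, BE]. If they are equivalent to each other, part (3) gives $c+\chi\in\{c',-1-c'\}$ with $\chi\in\mathbb Z$. For $c\notin\mathcal S$ this is the stated condition, and it is sufficient by [BEG1, Theorem 8.1].

For $c\in\mathcal S$, abelian localization on $X$ holds exactly when $c>0$; see [GS] and [L5, Theorem 1.1 and §2.4]. So positive parameters in $\mathcal S$ with integral difference give equivalent algebras.

Conversely, mutually inverse translation bimodules intertwine the global section functors. So localization at $c$ implies localization at $c+\chi$. This excludes $c+\chi=-1-c'$ and leaves $c'-c\in\mathbb Z$. ∎

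## References

- [AV] M. Artin, J.-L. Verdier, *Reflexive modules over rational double points*, Math. Ann. 270 (1985).
- [BE] R. Bezrukavnikov, P. Etingof, *Parabolic induction and restriction functors for rational Cherednik algebras*, Selecta Math. 14 (2009).
- [BEG1] Yu. Berest, P. Etingof, V. Ginzburg, *Cherednik algebras and differential operators on quasi-invariants*, Duke Math. J. 118 (2003).
- [BEG2] Yu. Berest, P. Etingof, V. Ginzburg, *Morita equivalence of Cherednik algebras*, arXiv:math/0207295.
- [BG] J. Bernstein, S. Gelfand, *Tensor products of finite and infinite dimensional representations of semisimple Lie algebras*, Compositio Math. 41 (1980).
- [BJ] V. Bavula, D. Jordan, *Isomorphism problems and groups of automorphisms for generalized Weyl algebras*, Trans. AMS 353 (2001).
- [BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of singularities*, arXiv:math/0401002; *Fedosov quantization in positive characteristic*, arXiv:math/0501247.
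- [BKK] A. Belov-Kanel, M. Kontsevich, *Automorphisms of the Weyl algebra*, Lett. Math. Phys. 74 (2005).
- [BPW] T. Braden, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions I*, Astérisque 384 (2016).
- [C] S. Castellan, *Automorphism groups of deformations and quantizations of Kleinian singularities*, arXiv:2309.17350.
- [D] J. Dixmier, *Quotients simples de l'algèbre enveloppante de $\mathfrak{sl}_2$*, J. Algebra 24 (1973).
- [DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
- [GS] I. Gordon, J. T. Stafford, *Rational Cherednik algebras and Hilbert schemes*, Adv. Math. 198 (2005).
- [Ha] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).
- [Ho] T. Hodges, *Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$*, Contemp. Math. 139 (1992).
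- [Ke] S. Kebekus, *Pull-back morphisms for reflexive differential forms*, Adv. Math. 245 (2013).
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.
- [KT] D. Kubrak, R. Travkin, *Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic $p$*, arXiv:1611.08340.
- [Le] P. Levy, *Isomorphism problems of noncommutative deformations of type D Kleinian singularities*, Trans. AMS 361 (2009).
- [Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. IHÉS 36 (1969).
- [L1] I. Losev, *Harish-Chandra bimodules over quantized symplectic singularities*, Transform. Groups 26 (2021).
- [L2] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, arXiv:1605.00592.
- [L3] I. Losev, *Derived equivalences for symplectic reflection algebras*, arXiv:1704.05144.
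- [L4] I. Losev, *Isomorphisms of quantizations via quantization of resolutions*, Adv. Math. 231 (2012).
- [L5] I. Losev, *Etingof conjecture for quantized quiver varieties II: affine quivers*, arXiv:1405.4998.
- [N] Y. Namikawa, *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011); part II, Kyoto J. Math. 50 (2010).
- [St] J. T. Stafford, *Homological properties of the enveloping algebra $U(\mathfrak{sl}_2)$*, Math. Proc. Cambridge Philos. Soc. 91 (1982).
- [T] A. Tikaradze, *Morita equivalence problem for symplectic reflection algebras*, arXiv:2404.03811.
- [XZ] C. Xu, Z. Zhuang, H. Guenancia, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, arXiv:2606.02401.
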